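\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{theorem}

\numberwithin{equation}{section}
\theoremstyle{change}
\theorembodyfont{\rmfamily}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Trees do not see colour:\\ causal isomorphism of noises}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Noises are classified up to stationary, causal and causally invertible
recoding: the filtration is a complete invariant. We deduce that the
Brownian web is such a recoding of white noise. We also construct a
black noise that is such a recoding of a single Brownian motion.
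\end{abstract}

\section*{Introduction}

Take a Brownian motion on the whole time axis, and reverse its
increments during the unit of time that follows each large move. The
result is again a Brownian motion. This recoding commutes with time
shifts and uses only the past. It can also be undone using only the
past (Lemma~\ref{flip}). Thus it preserves the information available at
each instant, but not the way this information is shared among time
intervals. In the language of Schramm and Tsirelson \cite{ST}, it keeps
the tree and changes the cube.

The continuous counterpart of a cube is a \emph{noise}, and the
counterpart of its tree is the filtration of the noise. White noises
are stable. Black noises, such as the Brownian web, are sensitive, and
cannot be driven by white noise in the usual, local way. An
automorphism of a finite tree can turn a stable function into a
sensitive one \cite{ST}. One might expect stationarity to restore the
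difference, so that no black noise could be obtained from a white one
by a recoding that commutes with shifts and is causal in both
directions. To ask for such a recoding is Wiener's coding problem
\cite{Wi}.

We solve the problem for noises by showing that nothing survives except
the tree. Two noises are related by such a recoding if and only if
their filtrations are isomorphic (Theorem~\ref{main}). In particular,
the Brownian web is a recoded white noise of infinite dimension
(Theorem~\ref{web}). Even one real Brownian motion can be recoded into
a black noise (Theorem~\ref{black}). The main tool is a rule for
restarting an isomorphism of filtrations, on which the encoder and the
decoder come to agree although they observe different noises.

\section{Noises and their filtrations}

All $\sigma$-fields and isomorphisms are understood mod~$0$. We follow
\cite{Ts} for the first definition.

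\begin{Def}\label{noise}
A \emph{noise} consists of a standard probability space
$(\Omega,\F,\Prob)$, a measurable group $(\theta_t)_{t\in\mathbb R}$ of
measure preserving maps, and nontrivial $\sigma$-fields $\F_{s,t}$,
$s<t$, generating $\F$, such that

(a) $f\circ\theta_h$ is $\F_{s+h,t+h}$-measurable whenever $f$ is
$\F_{s,t}$-measurable;

(b) for $r<s<t$, the $\sigma$-fields $\F_{r,s}$ and $\F_{s,t}$ are
independent and generate $\F_{r,t}$.
\end{Def}

Infinite endpoints have the obvious meaning. The \emph{white noise} of
dimension $d\in\{1,2,\dots,\infty\}$ is formed by the increments of $d$
independent two-sided Brownian motions. The \emph{first chaos} of a
noise consists of all $f\in L_2$ such that
\[
f=\E(f\mid\F_{-\infty,t})+\E(f\mid\F_{t,\infty})\quad\text{for all }t.
\]
For a white noise these are the Wiener integrals, and they generate
$\F$. A noise is \emph{black} if its first chaos is $\{0\}$.

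\begin{Def}
The \emph{filtration} of a noise is $(\F_{0,t})_{t\ge0}$, regarded on
the probability space given by $\F_{0,\infty}$. A \emph{causal
isomorphism} between two noises is an isomorphism of their probability
spaces that intertwines $\theta_t$ with $\theta'_t$ and sends
$\F_{-\infty,t}$ onto $\F'_{-\infty,t}$, for every $t$.
\end{Def}

An isomorphism of filtrations is a one-sided object, and no relation
with the shifts is required of it. A causal isomorphism commutes with
the shifts, but need not respect $\F_{s,t}$ for finite $s$.

We shall work at random times, so a concrete model will be useful. The
map $t\mapsto f\circ\theta_t$ is continuous in $L_2$. Splitting $[s,t]$
in two and shifting each half inwards, we see that $\F_{s,t}$ is
generated by the $\sigma$-fields $\F_{s+h,t-h}$, $h>0$. For rational
$\delta,\eta>0$, and for $f$ in a countable $L_2$-dense set of bounded
$\F_{-\delta,0}$-measurable functions, put
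\[
X_t=\frac1\eta\int_{t-\eta}^t f\circ\theta_u\,du .
\]
This process is stationary and has continuous paths, and $X_t$ is
$\F_{t-r,t}$-measurable, where $r=\delta+\eta$. We call $X$ a
\emph{probe of range} $r$. Since $X_t\to f\circ\theta_t$ in $L_2$ as
$\eta\to0$, the $\sigma$-field $\F_{s,t}$ is generated by the values
$X_u$, $s+r\le u\le t$, of the countably many probes. We may identify
$\Omega$ with the space of paths of the probes, and $\theta_t$ with the
shift.

For any time $\tau$, random or not, the \emph{noise after} $\tau$ is the
family
\[
N_\tau=(X_{\tau+u})_{u\ge r},\qquad X\text{ a probe of range }r .
\]
It is a random element of a Polish space. For nonrandom $s$, the
element $N_s$ generates $\F_{s,\infty}$, and its law $\nu$ does not
depend on $s$. An isomorphism of filtrations is thus an invertible map
$\Phi$ sending $\nu$ to $\nu'$, such that $\Phi$ and $\Phi^{-1}$ are both
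adapted.

\section{Cutting and splicing}

For a stopping time $\tau$ of the filtration, the \emph{piece} up to
$\tau$ consists of $\tau$ and the values $X_u$, $r\le u\le\tau$, of all
probes. It generates the $\sigma$-field of events prior to $\tau$. We
cut only at times that are announced one unit in advance.

\begin{lemma}\label{cut}
Let $\alpha$ be a finite stopping time and $\tau=\alpha+1$. Then
$N_\tau$ has the law $\nu$ and is independent of the piece up to $\tau$.
On the event $\{\tau\le t\}$, the $\sigma$-field $\F_{0,t}$ is generated
by this piece together with the part of $N_\tau$ up to time $t-\tau$.
\end{lemma}

\textsc{Proof.} For a nonrandom time these assertions follow from
Def.~\ref{noise}. They extend to any stopping time with countably many
values, by considering each value separately. In particular, they hold
for $\beta=\lceil\alpha\rceil$. The number $v=\tau-\beta\in(0,1]$ is
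determined by the piece up to $\beta$. Conditionally on that piece, $v$
is a constant and $N_\beta$ has the law $\nu$. It remains to apply the
nonrandom case to $N_\beta$ at time $v$. \qed

Now apply the same stopping rule to $N_\tau$, and so on. We get
\emph{restart times} $0=\tau_0<\tau_1<\dots$ and a sequence of
independent, identically distributed pieces. The times $\tau_n-1$,
$n\ge1$, will be called \emph{announcements}. By Lemma~\ref{cut} and
induction, $\F_{0,t}$ is generated by the pieces completed by time $t$
and the elapsed part of the current piece. Since $\tau\ge1$, the pieces
together determine $N_0$. So cutting into pieces is an isomorphism of
probability spaces. Its inverse will be called splicing.

Let $\Phi$ be an isomorphism between the filtrations of two noises. It
sends $\alpha$ to a stopping time of the second filtration, and hence
sends pieces to pieces. Define a map $\Psi$ as follows: cut, apply
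$\Phi$ to each piece, and splice. By the above description of
$\F_{0,t}$, the map $\Psi$ is again an isomorphism of filtrations. Its
inverse is obtained from $\Phi^{-1}$ in the same way. By construction,
the part of $\Psi(N_0)$ after $\tau_n$ is $\Psi(N_{\tau_n})$.

A \emph{run from} $s$ is the application of $\Psi$ to $N_s$, with all
times shifted by $s$. An \emph{inverse run} applies $\Psi^{-1}$ to the
second noise. We need two properties of runs, which hold for inverse
runs as well.

\begin{itemize}
\item[(R1)] The output of a run from $s$ is a copy of the second noise on
$[s,\infty)$. For $b\ge s$, its part before $b$ is
$\F_{-\infty,b}$-measurable, and its part after $b$ is independent of
$\F_{-\infty,b}$.
\item[(R2)] If two runs on the same input restart at the same time, then
their outputs after that time coincide.
\end{itemize}
For the independence in (R1), note that the output before $b$ generates
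$\F_{s,b}$, and that the whole run is independent of $\F_{-\infty,s}$.

\section{Alarms}

By an \emph{alarm set of range} $w$ we mean a closed stationary random
set
\begin{equation}\label{alarm}
E=\{t: X_{t-2i}\ge u\ \text{ for } i=0,\dots,k-1\},
\end{equation}
where $X$ is a probe of range at most $1$, $u$ is a number, and
$2\le 2k\le w$. Whether $t\in E$ is decided by the noise on $[t-w,t]$.
In particular, it can be read from any piece that covers $[t-w,t]$.

\begin{lemma}\label{alarms}
For any two noises there are alarm sets $E$ in the first and $E'$ in the
second, of a common range $w$, such that the numbers
\[
h=\Prob\bigl(E\cap[0,w)\ne\emptyset\bigr),\qquad
h'=\Prob\bigl(E'\cap[0,w)\ne\emptyset\bigr)
\]
satisfy $0<100h\le h'\le 1/12$. For these sets,
\begin{equation}\label{quiet}
\Prob\bigl(E\cap[-6w,0)=\emptyset,\ E\cap[0,w)\ne\emptyset\bigr)\ge h/4,
\end{equation}
and the same holds for $E'$ with $h'$ in place of $h$.
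\end{lemma}

\textsc{Proof.} Choose a nonconstant probe $X$ of range at most $1$, and
a number $u$ with $0<p=\Prob(X_0\ge u)<1$. By continuity of paths,
$q=\Prob(\max_{[0,\eta]}X\ge u)<1$ for some $\eta\in(0,1]$. The
restrictions of $X$ to the intervals $[-2i,-2i+\eta]$ are independent.
Hence the set \eqref{alarm} satisfies
\[
p^k\le\Prob\bigl(E\cap[0,w)\ne\emptyset\bigr)\le(w/\eta+1)\,q^k .
\]
Do the same in the second noise, with $k'=\lceil\sqrt k\,\rceil$ in place
of $k$, and take $w=2k$. Then $h'\to0$ and $h/h'\to0$ as $k\to\infty$,
which gives the first assertion.

Call the block $[iw,(i+1)w)$ empty if it misses $E$, and occupied
otherwise. The state of block $0$ is independent of the states of
blocks $-7,\dots,-2$. So, with probability at least $h(1-6h)\ge h/2$,
these six blocks are empty and block $0$ is occupied. In that case one
of the blocks $-1$ and $0$ is occupied and preceded by six empty blocks.
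Stationarity gives \eqref{quiet}. The proof for $E'$ is the same. \qed

\section{The main result}

\begin{theorem}\label{main}
Two noises are causally isomorphic if and only if their filtrations are
isomorphic. In that case the causal isomorphism can be chosen with
exponentially short memory: there are $C,c>0$ such that, in either
direction and for every $L>0$, the output after time $0$ equals a
function of the input after time $-L$, outside an event of probability
at most $Ce^{-cL}$.
\end{theorem}

Let $\Phi$ be an isomorphism of the filtrations. We shall let the
starting time of a run tend to $-\infty$. By (R2), what we need is that
different runs restart together. Restarting at the alarms $E$ would
synchronize the runs, but not the inverse runs: each inverse run
produces its own copy of $E$. So we use both alarm sets, and must keep
each from spoiling the work of the other. The rarity of $E$ protects
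$E'$, and a delay protects $E$.

Take $E,E',w$ from Lemma~\ref{alarms}. Let $\sigma$ be the first point
of $E\cap[w,\infty)$ for the noise $N_0$, and let $\sigma'$ be the first
point of $E'\cap[w,\infty)$ for the noise $\Phi(N_0)$. Both are finite
stopping times. Build $\Psi$ as in Sect.~2 from
\begin{equation}\label{rule}
\alpha=\min(\sigma,\ \sigma'+4w).
\end{equation}

A run, direct or inverse, involves a copy of each noise, and so a copy
of each alarm set. By \eqref{rule}, every announcement belongs to
$E\cup(E'+4w)$. We also need a converse:
\begin{itemize}
\item[(R3)] Suppose that a run started before $a-2w$ makes no
announcement in $[a-2w,t)$. If either $a\le t\in E$, or
$a\le t-4w\in E'$, then the run announces at $t$.
\end{itemize}
Indeed, consider the piece that makes the first announcement in
$[a-2w,\infty)$. It began before $a-2w+1\le a-w$, and its announcement
is not earlier than $t$. Therefore it covers the stretch of noise that
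decides the alarm in question, and by \eqref{rule} its announcement is
not later than $t$.

\begin{lemma}\label{sync}
For any two runs on the same input, started at nonrandom times not later
than $a-7w$, the conditional probability, given $\F_{-\infty,a-7w}$, of a
common restart in $[a,a+6w]$ is at least $h/8$. The same holds for
inverse runs, given $\F'_{-\infty,a-7w}$.
\end{lemma}

\textsc{Proof.} \emph{Direct runs.} The two runs share the set $E$, and
their outputs have alarm sets $E'_1,E'_2$. Consider the events
\[
\begin{aligned}
G&=\{E\cap[a-2w,a)=\emptyset,\ E\cap[a,a+w)\ne\emptyset\},\\
B_i&=\{E'_i\cap[a-6w,a-3w)\ne\emptyset\},\qquad i=1,2.
\end{aligned}
\]
On $G\setminus(B_1\cup B_2)$, let $t$ be the first point of $E$ in
$[a,a+w)$. The interval $[a-2w,t)$ misses $E$ and both sets $E'_i+4w$,
so neither run announces in it. By (R3), both announce at $t$.

The event $B_i$ depends on the $i$th output on $[a-7w,a-3w]$. By (R1), it
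is $\F_{-\infty,a-3w}$-measurable, and its conditional probability given
$\F_{-\infty,a-7w}$ is at most $3h'$. The event $G$ is
$\F_{a-3w,a+w}$-measurable, and hence independent of
$\F_{-\infty,a-3w}$. (This is the purpose of the delay in \eqref{rule}.)
By \eqref{quiet}, the conditional probability of
$G\setminus(B_1\cup B_2)$ is at least $(h/4)(1-6h')\ge h/8$.

\emph{Inverse runs.} Now the runs share $E'$, and their outputs have
alarm sets $E_1,E_2$. Put
\[
\begin{aligned}
G'&=\{E'\cap[a-6w,a)=\emptyset,\ E'\cap[a,a+w)\ne\emptyset\},\\
B'_i&=\{E_i\cap[a-2w,a+5w)\ne\emptyset\},\qquad i=1,2.
\end{aligned}
\]
On $G'\setminus(B'_1\cup B'_2)$, let $t-4w$ be the first point of $E'$ in
$[a,a+w)$. Then $t<a+5w$, and the interval $[a-2w,t)$ misses $E'+4w$ and
both sets $E_i$. By (R3), both runs announce at $t$.

Each of the events $G',B'_1,B'_2$ is independent of
$\F'_{-\infty,a-7w}$. We know nothing about their joint law, but
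\eqref{quiet} bounds the conditional probability of
$G'\setminus(B'_1\cup B'_2)$ from below by $h'/4-14h\ge h/8$.

In both cases the common restart occurs at $t+1\in[a,a+6w]$. \qed

\textsc{Proof of the theorem.} Suppose first that the filtrations are
isomorphic, and let $\Psi$ be as above. For $s\le b$, denote by $Y^s_b$
the output of the run from $s$, restricted to the time after $b$. Apply
Lemma~\ref{sync} to consecutive intervals of length $13w$, and use (R2).
We get constants $C,c>0$ such that
\begin{equation}\label{cauchy}
\Prob\bigl(Y^{s}_b\ne Y^{\tilde s}_b\bigr)\le Ce^{-c(b-s)}
\qquad\text{for }\tilde s\le s\le b .
\end{equation}
The same estimate holds for inverse runs.

By \eqref{cauchy} and the Borel--Cantelli lemma, $Y^s_b$ is eventually
constant as $s\to-\infty$ along the integers. Its limit $Y_b$ satisfies
\begin{equation}\label{tail}
\Prob(Y^s_b\ne Y_b)\le Ce^{-c(b-s)}\qquad\text{for all real }s\le b .
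\end{equation}
The elements $Y_b$ are consistent in $b$, and each has the law $\nu'$.
They define a measure preserving map $\Lambda:\Omega\to\Omega'$. By (R1),
$\Lambda^{-1}\F'_{-\infty,t}\subset\F_{-\infty,t}$. A shift of the input
only shifts the starting times of the runs, so by \eqref{tail} the map
$\Lambda$ commutes with the shifts. The inverse runs give a map
$\Lambda':\Omega'\to\Omega$ with the same properties.

We check that $\Lambda'\Lambda$ is the identity. Let $s<b'<b$. The output
of the run from $s$ is a copy of the second noise on $[s,\infty)$. On
this copy, the inverse run from $s$ returns exactly $N_s$. By
\eqref{cauchy} for inverse runs, the inverse run from $b'$ on the same
copy returns $N_b$ after time $b$, except with probability
$Ce^{-c(b-b')}$. The input of the latter run is $Y^s_{b'}$, which equals
$Y_{b'}$ except with probability $Ce^{-c(b'-s)}$. Letting $s\to-\infty$
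and then $b'\to-\infty$, we see that $\Lambda'\Lambda\omega$ and $\omega$
agree after $b$, almost surely. Since $b$ is arbitrary,
$\Lambda'\Lambda$ is the identity. So is $\Lambda\Lambda'$, by the same
argument. Thus $\Lambda$ is a causal isomorphism, and \eqref{tail} is the
stated bound on its memory.

Conversely, write each probability space as the product of its parts
before and after time $0$. A causal isomorphism then has the form
$(x,y)\mapsto(\varphi(x),\Phi_x(y))$. We have
$\F_{-\infty,t}=\F_{-\infty,0}\otimes\F_{0,t}$ for $t>0$. So, for almost
every $x$, the map $\Phi_x$ is an isomorphism that sends $\F_{0,t}$ onto
$\F'_{0,t}$ for all rational $t>0$. This extends to all $t$, since
$\F_{0,t}$ is generated by the $\F_{0,u}$ with $u<t$. \qed

\section{Black noises that are causally white}

Consider the flow of coalescing Brownian motions, that is, the Brownian
web \cite{FINR}, on the circle or on the line. A path starts from each
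space-time point. Each path is a Brownian motion in the filtration of
the flow. Two paths have zero covariation until they meet, and coincide
afterwards. Let $\F_{s,t}$ be generated by the paths that start in
$[s,t]$, observed up to time $t$. These $\sigma$-fields form a noise, and
this noise is black \cite[Sect.~7]{Ts}, \cite{LR}.

\begin{theorem}\label{web}
The Brownian web is causally isomorphic to the white noise of infinite
dimension, with exponentially short memory in both directions.
\end{theorem}

\textsc{Proof.} By Theorem~\ref{main}, it suffices to generate the
filtration by a sequence of independent Brownian motions. Enumerate the
rational space-time points with nonnegative time coordinate, and let
$\gamma_1,\gamma_2,\dots$ be the paths that start from them. By
continuity in probability of the flow, these paths generate the
filtration. Call $\gamma_i$ \emph{alive} from its birth until it first
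meets some $\gamma_j$ with $j<i$. Its \emph{rank} at time $t$ is
\[
\rho_i(t)=1+\#\{j<i:\gamma_j\text{ is alive at }t\}.
\]
For a fixed $t>0$, the positions at time $t$ of the paths born before $t$
are almost surely dense. At each of these positions, the path of least
index is alive. Hence every rank is held by exactly one living path, for
almost all $t$. Put
\[
W_k(t)=\sum_i\int_0^t
\mathbf 1\{\gamma_i\text{ is alive at }u,\ \rho_i(u)=k\}\,d\gamma_i(u).
\]
The terms are orthogonal, and $\langle W_k\rangle_t=t$. Living paths
occupy distinct positions, so $\langle W_k,W_l\rangle=0$ for $k\ne l$. By
L\'evy's theorem, the $W_k$ are independent Brownian motions in the
filtration of the web.

Suppose that $\gamma_1,\dots,\gamma_{i-1}$ are adapted to $(W_k)$. Then
so is $\rho_i$, which changes finitely many times. The path $\gamma_i$
follows the increments of $W_{\rho_i}$ from its birth until it meets an
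earlier path in the list, and then follows that path. So $\gamma_i$ is
adapted to $(W_k)$ as well. By induction, the $W_k$ generate the
filtration. \qed

The infinite dimension of the web is not the reason for its blackness.
To see this, we return to the recoding described in the Introduction.
Let $V$ be a two-sided Brownian motion, of which only the increments are
used. Call $s$ a \emph{trigger} if $|V_s-V_{s-1}|\ge1$. Let $\eps_t=-1$
if $[t-1,t]$ contains a trigger, and $\eps_t=+1$ otherwise. Define $AV$
by
\[
d(AV)_t=\eps_t\,dV_t .
\]
The sign $\eps_t$ depends only on the increments of $V$ on $[t-2,t]$. Its
mean $m=\E\eps_t$ satisfies $|m|<1$.

\begin{lemma}\label{flip}
The map $A$ is a causal isomorphism of the one-dimensional white noise
with itself.
\end{lemma}

\textsc{Proof.} By L\'evy's theorem $AV$ is a Brownian motion, and $A$ is
clearly causal and commutes with the shifts. We must recover the past of
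$V$ from the past of $AV$.

The set $\{\eps=-1\}$ is a union of intervals of length $1$. So $\eps$
changes sign at most twice inside any interval of length $1$. In
particular, $AV$ is defined path by path, and $V_s-V_{s-1}$ is a sum of
at most three increments of $\pm AV$ within $[s-1,s]$. Almost surely,
there are arbitrarily remote negative integers $u$ such that the
oscillation of $AV$ on $[u-3,u]$ is less than $1/3$. For such $u$ there
is no trigger in $[u-2,u]$, so $V$ and $AV$ have the same increments on
$[u-1,u]$.

Let two paths have the same image up to a time $T>u$, with $u$ as above.
Suppose that their increments agree on $[u-1,t]$, where $u\le t<T$. Then
they have the same triggers in $[t-1,t]$. If $(t-1,t]$ contains a
trigger, both signs equal $-1$ just after $t$. Otherwise both equal $+1$
just after $t$, since the sets of triggers are closed. In either case the
increments agree a little beyond $t$. By continuity they agree on
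$[u-1,T]$. Thus the past of $AV$ determines the past of $V$, on a Borel
set of full measure. \qed

\begin{theorem}\label{black}
There is a black noise that is causally isomorphic to the
one-dimensional white noise. In particular, its filtration is generated
by a single real Brownian motion.
\end{theorem}

\textsc{Proof.} \emph{The construction.} Let $A_\ell$ be the map $A$ with
time unit $\ell$ and space unit $\sqrt\ell$. Let $W_0$ be a two-sided
Brownian motion, and let $\G_t$ be generated by its increments before
$t$. We choose numbers $1=\ell_0>\ell_1>\dots$ inductively, and put
$W_{j+1}=A_{\ell_j}^{-1}W_j$. By Lemma~\ref{flip}, every $W_j$ is a
Brownian motion with the same past $\G_t$. We have
\[
dW_j=\eps^j\,dW_{j+1},\qquad dW_0=\pi^j\,dW_j,\qquad
\pi^j=\eps^0\cdots\eps^{j-1},
\]
where the sign $\eps^j_t$ has mean $m$ and depends only on the increments
of $W_{j+1}$ on $[t-2\ell_j,t]$.

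Once $W_0,\dots,W_j$ are defined, take $\ell_j\le\ell_{j-1}/2$ so small
that the following two conditions hold, the distances being in $L_2$.
\begin{itemize}
\item[(i)] Let $\xi=W_i(v)-W_i(u)$, where $i\le j$ and $u,v$ are among the
first $j$ rationals in a fixed enumeration. For every $s$, the variable
$\xi$ is within $1/j$ of its conditional expectation given the increments
of $W_j$ outside $[s,s+4\ell_j]$.
\item[(ii)] Both $\pi^j_t$ and $\eps^{j-1}_t$ are within $1/j$ of their
conditional expectations given $\G_{t-5\ell_j}$.
\end{itemize}
Condition (i) can be met because the loss from hiding an interval of
length $\delta$ tends to $0$ with $\delta$, uniformly in its location.
This is clear for polynomials in finitely many increments of $W_j$, and
extends to all of $L_2$ by density. Condition (ii) does not depend on
$t$, by stationarity, and can be met because $\G_{t-}=\G_t$.

Write $W_j[a,b]$ for the $\sigma$-field of the increments of $W_j$ on
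$[a,b]$, trivial if $a\ge b$. Define
\begin{equation}\label{new}
\F_{s,t}=\bigvee_j W_j[s+4\ell_j,\,t].
\end{equation}
The $\sigma$-fields on the right increase with $j$, since
\[
W_j[s+4\ell_j,t]\subset W_{j+1}[s+2\ell_j,t]\subset
W_{j+1}[s+4\ell_{j+1},t].
\]

\emph{It is a noise.} Def.~\ref{noise}(a) holds because all the maps
commute with the shifts. Each term in \eqref{new} is independent of
$\G_s$, and hence so is their increasing union $\F_{s,t}$. Since
$\F_{r,s}\subset\G_s$, the independence in Def.~\ref{noise}(b) follows.

The $\sigma$-field $\F_{r,t}$ contains $\F_{r,s}\vee\F_{s,t}$, and is
generated by the increments $\xi$ of the $W_i$ over rational intervals
inside $[r+4\ell_i,t]$. For $j\ge i$, such a $\xi$ is measurable with
respect to $W_j[r+4\ell_j,t]$. So, for large $j$, the conditional
expectation in (i) is measurable with respect to
\[
W_j[r+4\ell_j,s]\vee W_j[s+4\ell_j,t]\subset\F_{r,s}\vee\F_{s,t}.
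\]
Letting $j\to\infty$ in (i) shows that $\xi$ is
$\F_{r,s}\vee\F_{s,t}$-measurable. This completes
Def.~\ref{noise}(b).

Clearly $\F_{-\infty,t}=\G_t$. Thus the identity map is a causal
isomorphism between this noise and the white noise of $W_0$.

\emph{It is black.} Let $f$ belong to the first chaos, and put
$Z_t=\E(f\mid\G_t)$. Then $Z_t-Z_s=\E(f\mid\F_{s,t})$. By martingale
representation,
\[
f=\int\kappa\,dW_0=\int\kappa^j\,dW_j,\qquad \kappa^j=\kappa\,\pi^j ,
\]
for a predictable square integrable $\kappa$. The integral
$\int_u^v\kappa^j_t\,dt$ is the covariation of $Z$ and $W_j$ on $[u,v]$,
so it is $\F_{u-4\ell_j,v}$-measurable. Differentiate from the left. For
almost every $t$ and all $j$, the variable $\kappa^j_t$ is square
integrable and $\F_{t-5\ell_j,t}$-measurable, and hence independent of
$\G_{t-5\ell_j}$. Fix such a $t$.

We have $\kappa_t=\pi^j_t\kappa^j_t$. By (ii) and this independence,
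\[
\E\,\bigl|\E(\kappa_t\mid\G_{t-5\ell_j})\bigr|
\le|\E\kappa^j_t|+\|\kappa_t\|_2/j .
\]
The left side tends to $\E|\kappa_t|$, so
$\E|\kappa_t|\le\liminf_j|\E\kappa^j_t|$. On the other hand,
$\kappa^{j-1}_t=\eps^{j-1}_t\kappa^j_t$, and the same reasoning gives
\[
|\E\kappa^{j-1}_t|\le|m|\,|\E\kappa^j_t|+\|\kappa_t\|_2/j
\le|m|\,\E|\kappa_t|+\|\kappa_t\|_2/j .
\]
Therefore $\E|\kappa_t|\le|m|\,\E|\kappa_t|$. Since $|m|<1$, we get
$\kappa_t=0$, and so $f=0$.

The last assertion of the theorem follows from Theorem~\ref{main}. \qed

\section{Connections to other work}

Noise stability and sensitivity come from \cite{BKS}. Their dependence on
the choice of a cube within a tree is the theme of \cite{ST}, and
innovations in continuous time are surveyed in \cite{ICM}. In these
terms, Theorem~\ref{web} says that the Brownian web, although sensitive
in its own cube, is tree stable, even by way of an automorphism that
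commutes with the shifts.

Wiener's problem \cite{Wi} was studied in discrete time by Rosenblatt
\cite{Ro}. For independent sequences the analogue of Theorem~\ref{main}
is trivial, because time comes already divided into blocks. In continuous
time the blocks must be manufactured, and recognized from both sides.
Without causality, Ornstein's theorem \cite{Or} makes all noises
isomorphic, since they are Bernoulli flows of infinite entropy. Without
stationarity, generating Brownian motions are known for various
stationary processes; see \cite{ES} for Brownian motion on the circle.
That the filtration of the web is Brownian is probably folklore. The
content of Theorem~\ref{web} is that causality and stationarity can be
had together.

Cutting at rare patterns is the marker method of Keane and Smorodinsky
\cite{KS}; Kosloff and Soo \cite{KoS} developed finitary isomorphisms for
Brownian motions. Starting the runs in the remote past is coupling from
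the past \cite{PW}. Our addition is the rule \eqref{rule}, which
synchronizes both directions without any control on $\Phi$.

The first black noise was built by Tsirelson and Vershik \cite{TV}, and
the idea of composing nonlinear maps on finer and finer time scales is
theirs. Here the maps are invertible and causal, which is why the
filtration stays one-dimensional. We know of no earlier black noise whose
filtration is generated by finitely many Brownian motions.

Not every noise is causally white, even if all its martingales are
continuous. Warren's noise \cite{W2} carries a sticky Brownian motion,
whose filtration is not cosy \cite{W1}. By Tsirelson's criterion
\cite{Tri} the filtration of this noise is not Brownian, so
Theorem~\ref{main} rules out a causal isomorphism with white noise.

Theorem~\ref{main} reduces the stationary problem to the nonstationary
one. It does not decide which filtrations are Brownian. In particular, is
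the black noise of critical percolation \cite{SS}, swept by a moving
line, causally white? We leave this open.

\end{document}
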